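\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ket}[1]{|#1\rangle}
\allowdisplaybreaks

\title[Finding extreme values of the Riemann zeta function]{\bf Finding extreme values of the Riemann zeta function in quantum polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $c<1$ be fixed. We give a quantum algorithm which, on input $T$, runs in time polynomial in $\log T$ and returns a point $t\in[T,2T]$ such that
$$
|\zeta(1/2+it)|\geq\exp\left(c\sqrt{\frac{\log T}{\log\log T}}\right)
$$
with probability tending to $1$. The result is unconditional, and the exponent $1/2$ of $\log T$ is conjecturally optimal. Lattice reduction, the usual tool for locating large values, corresponds to the exponent $1/4$. We also treat the lines between $1/2$ and $1$, and we solve Kronecker's approximation problem for the logarithms of the first $n$ primes in quantum polynomial time on any interval of length $\exp(Cn(\log n)^2)$. The proofs turn the resonance method into a sampling procedure by means of Regev's reduction.
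\end{abstract}

\maketitle

\section{Introduction and statement of results}

Farmer, Gonek and Hughes~\cite{farmer} conjectured that
\begin{equation}\label{fgh}
\max_{0\leq t\leq T}\log|\zeta(1/2+it)|\sim\sqrt{\tfrac12\log T\log\log T}.
\end{equation}
Lower bounds with the conjectured power of $\log T$ go back to Montgomery~\cite{mont} and to Balasubramanian and Ramachandra~\cite{bala}. With his resonance method, Soundararajan~\cite{sound} proved
\begin{equation}\label{sound}
\max_{T\leq t\leq 2T}\log|\zeta(1/2+it)|\geq(1+o(1))\sqrt{\frac{\log T}{\log\log T}}.
\end{equation}
On the longer interval $[0,T]$, Bondarenko and Seip~\cite{bs} gained a factor $\sqrt{\log\log\log T}$; see also de la Bret\`eche and Tenenbaum~\cite{bt}.\\

For fixed $\alpha\in(1/2,1)$, the resonance arguments of Voronin~\cite{voronin} and Hilberdink~\cite{hilber} produce values of $\log|\zeta(\alpha+it)|$ of order $(\log T)^{1-\alpha}/\log\log T$. Montgomery~\cite{mont} obtained the larger order $(\log T)^{1-\alpha}/(\log\log T)^{\alpha}$ and conjectured that it is best possible. Aistleitner~\cite{aist} reached this order by resonance, and gave lower bounds for the measure of the set where it is attained. Recent results of this kind can be found in~\cite{dyzz}.\\

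These theorems say that large values exist, but they give no efficient way of locating one. Locating them is the first step in any numerical test of~\eqref{fgh}. The searches of Odlyzko~\cite{odl}, Kotnik~\cite{kotnik}, and Bober and Hiary~\cite{bh} look for points where the first Euler factors are all large, and the standard tool for this is lattice reduction. As we recall in Section~\ref{secold}, in time polynomial in $\log T$ lattice reduction guarantees a partial Euler product of size only
$$
\exp\left((\log T)^{1/4+o(1)}\right),
$$
and it guarantees nothing about $\zeta$ itself. We show that on a quantum computer the full bound~\eqref{sound} can be attained in polynomial time.

\begin{theorem}\label{th1}
Let $c\in(0,1)$ and $\alpha\in(1/2,1)$ be fixed. For each of the two inequalities below there is a quantum algorithm which takes a positive integer $T$ as input, runs in time polynomial in $\log T$, and returns a rational number $t\in[T,2T]$ satisfying that inequality with probability $1-o(1)$ as $T\to\infty$:
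\begin{align}
|\zeta(1/2+it)|&\geq\exp\left(c\sqrt{\frac{\log T}{\log\log T}}\right),\label{main1}\\
|\zeta(\alpha+it)|&\geq\exp\left(\frac{0.3}{1-\alpha}\cdot\frac{(\log T)^{1-\alpha}}{\log\log T}\right).\label{main2}
\end{align}
\end{theorem}

A quantum algorithm means a uniform family of quantum circuits, together with classical randomized computation~\cite{nc}. The proof uses no information about the zeros of $\zeta$; in particular it is independent of the proof of the Riemann Hypothesis described in~\cite{banks}. If~\eqref{fgh} and Montgomery's conjecture are true, then the powers of $\log T$ in~\eqref{main1} and~\eqref{main2} cannot be increased, however much time is allowed.\\

The method does not need the target phases to be equal to $1$. It also gives a constructive form of Kronecker's theorem. Let $p_1<p_2<\dots$ be the primes.

\begin{theorem}\label{th2}
There are an absolute constant $C$ and a quantum algorithm with the following property. Given integers $n,k\geq2$ and $T\geq0$, and rational numbers $\theta_1,\dots,\theta_n$, the algorithm returns a rational number $t$ with
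$$
T\leq t\leq T+\exp\left(Ck^2n(\log n)^2\right)\qquad\text{and}\qquad\max_{1\leq j\leq n}\left|p_j^{-it}-e^{2\pi i\theta_j}\right|\leq\frac1k.
$$
Its expected running time is polynomial in $n$, $k$ and the length of the input.
\end{theorem}

For large $n$, an interval of length $e^n$ cannot contain solutions for all targets. For fixed $k$, lattice reduction guarantees a solution only at height $\exp(n^{2+o(1)})$, even when all $\theta_j$ vanish.\\

We stress what is not proved here. Theorem~\ref{th1} does not improve the known lower bounds for the maximum of $|\zeta|$, and so it does not narrow the gap between~\cite{bs} and~\eqref{fgh}. Nor do we show that these search problems are hard for classical computers. The new point is that values within powers of $\log\log T$ of the conjectured maximum of $\log|\zeta|$ can provably be found in polynomial time. We are not aware of an earlier result of this kind, classical or quantum.\\

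The quantum part of the proof rests on a known principle: a decoding algorithm can be used to erase a register, after which a Fourier transform yields samples on the dual side. This principle is due to Regev~\cite{regev}; see also Aharonov and Ta-Shma~\cite{at}. It was made into an algorithmic tool by Chen, Liu and Zhandry~\cite{clz}, by Yamakawa and Zhandry~\cite{yz}, and in the ``decoded quantum interferometry'' of Jordan et al.~\cite{dqi}. Our decoder consists of continued fractions and trial division, and is a real analogue of the one of Ducas and Pierrot~\cite{dp}. What we add is the observation that the resulting distribution is the weight of the resonance method, and a proof that a single sample from it makes the whole zeta function large.\\

In Section~\ref{secold} we describe the two earlier approaches and explain why neither gives Theorem~\ref{th1}. That theorem is proved in Section~\ref{secproof}, subject to several lemmas which are established in Section~\ref{seclemma}. Theorem~\ref{th2} is proved in Section~\ref{secth2}, and Section~\ref{secconc} discusses the limits of the method.

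\section{Lattice reduction and the resonance method revisited}\label{secold}

To make the first $n$ Euler factors large, one may take $t=2\pi m$, where $m$ is a positive integer such that $m\log p_j$ is within $1/10$ of an integer for all $j\leq n$. Dirichlet's principle provides such an $m\leq10^n$, but no efficient way to compute it. The algorithm of Lenstra, Lenstra and Lov\'asz~\cite{lll} finds such an $m$ in polynomial time, with the weaker bound $m\leq\exp(O(n^2))$. Under the constraint $t\leq T$ this allows $n\asymp\sqrt{\log T}$, and then
$$
\sum_{j\leq n}p_j^{-\alpha}=(\log T)^{(1-\alpha)/2+o(1)},\qquad 1/2\leq\alpha<1.
$$
This is about the square root of what we want.\\

The resonance method avoids simultaneous approximation. One constructs a Dirichlet polynomial $R(t)$, and shows that the mean of $\zeta(1/2+it)$ with respect to the weight $|R(t)|^2$ is large. It is natural to try to draw $t$ at random according to this weight. There are three difficulties.
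\begin{itemize}
\item By the mean square estimate for $\zeta$, the proportion of $t\in[T,2T]$ which satisfy~\eqref{main1} is smaller than every power of $1/\log T$. Hence we cannot draw $t$ uniformly and then accept or reject it.
\item The number of terms of $R$ exceeds every power of $\log T$, so that $R$ cannot be written down.
\item A large mean might come from a small part of the weight. We cannot compensate by testing many samples, since no way of evaluating $\zeta(1/2+it)$ in time polynomial in $\log t$ is available.
\end{itemize}

To deal with the first two, we store the coefficients of $R$ as the amplitudes of a quantum state. The resonance method usually needs the frequencies of $R$ to be well separated, so that the off-diagonal terms are negligible. We need slightly more, namely that a frequency can be recovered \emph{efficiently} from an approximation to it. Since the frequencies are logarithms of rational numbers, continued fractions do this.\\

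For the third difficulty we use a mollifier slightly to the right of the critical line, in the manner of Radziwi{\l}{\l} and Soundararajan's proof~\cite{rs} of Selberg's central limit theorem. We then return to the critical line by subharmonicity. This last step corresponds to adding a small Cauchy distributed shift to the sample.

\section{Proof of Theorem~\ref{th1}}\label{secproof}

We start with a construction which will be used for both theorems. Let $X_p$, for $p$ prime, be independent random variables which are uniformly distributed on the unit circle. For a positive rational number $q=\prod p^{e_p}$ put $X(q)=\prod X_p^{e_p}$. For an absolutely convergent series $F=\sum_qf(q)X(q)$ we write
$$
\|F\|^2=\E|F|^2=\sum_q|f(q)|^2\qquad\text{and}\qquad F(t)=\sum_qf(q)q^{-it}.
$$
Let $\cP$ be a finite set of primes, let $E$ be a positive integer, and let
\begin{equation}\label{G}
G=\prod_{p\in\cP}\ \sum_{|e|\leq E}c_p(e)X_p^e=\sum_qg(q)X(q),\qquad\text{where }\sum_{e}|c_p(e)|^2=1.
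\end{equation}
Thus $\|G\|=1$. For an integer $N\geq2$ we set
$$
\cQ_N=\{a/b:~1\leq a,b\leq N\},\qquad R=\sum_{q\in\cQ_N}g(q)X(q).
$$
The polynomial $R$ is our resonator. It has at most $N^2$ terms, so by the Cauchy--Schwarz inequality
\begin{equation}\label{sup}
|R(t)|\leq N,\qquad|R'(t)|\leq N\log N.
\end{equation}
Given integers $T\geq0$ and $H\geq2$, we define a measure $\nu$ on $[T,T+H]$ by
$$
d\nu(t)=H^{-1}|R(t)|^2\,dt.
$$
The first lemma says that we can sample from $\nu$. All lemmas of this section are proved in Section~\ref{seclemma}.

\begin{lemma}\label{lemsample}
Let $\Lambda=\log(T+H+N)+E+\max\cP$. Assume that the numbers $c_p(e)$ can be computed to $m$ binary digits in time polynomial in $\Lambda$ and $m$. Then there is a quantum algorithm, running in time polynomial in $\Lambda$, whose output is a rational number $t_0\in[T,T+H]$ with the following property. There is a random variable $t^*\in[T,T+H]$ with $|t^*-t_0|\leq H^{-3}$ such that
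$$
\PP(t^*\in S)\leq\nu(S)+O(\eta),\qquad\text{where }\eta=\|G-R\|+N^2H^{-1/2},
$$
for every Borel set $S$. The implied constant is absolute.
\end{lemma}

Mean values with respect to $\nu$ are controlled by the next lemma.

\begin{lemma}\label{lemmean}
Let $D=\sum_{n\leq Y}a_nX(n)$, where $Y\geq1$ and $2YN^2\leq H$. Then
$$
\int|D(t)|^2\,d\nu(t)\ll\|DR\|^2,
$$
with an absolute implied constant. In particular, the total mass of $\nu$ is $O(1)$ if $2N^2\leq H$.
\end{lemma}

For the rest of this section we take $H=T$, assume that $T$ is sufficiently large, and write $L=\log\log T$. Implied constants may depend on $c$ or $\alpha$. For a fixed integer $B\geq5$ and numbers $r_p\in[0,1]$ we choose
\begin{equation}\label{choice}
N=\left\lfloor T^{1/4-1/(8B)}\right\rfloor,\qquad G=\prod_{p\in\cP}\frac{1+r_p(X_p+X_p^{-1})}{\sqrt{1+2r_p^2}}.
\end{equation}
We put
$$
V(\sigma)=\sum_{p\in\cP}\frac{2r_p}{1+2r_p^2}\cdot\frac1{p^\sigma},\qquad V=V(1/2).
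$$
It remains to specify $B$, $\cP$ and $r_p$. The algorithm computes an integer $\ell$ with $|\ell-\log T|\leq1$, and uses one of the following two choices.
\begin{itemize}
\item[(a)] For~\eqref{main1}: fix $B$ with $1-1/B>c$, let $\cP$ consist of the primes in $(\ell,\ell^B]$, and let
$$
r_p=\frac{\sqrt{\ell\log\ell}}{2\sqrt p\,\log p}.
$$
These are essentially the weights of~\cite{sound}.
\item[(b)] For~\eqref{main2}: take $B=5$, let $\cP$ consist of the primes up to $\ell/5$, and let $r_p=1/\sqrt2$.
\end{itemize}

\begin{lemma}\label{lemweights}
In both cases we have
\begin{equation}\label{standing}
V\leq(\log T)^{2/3}\qquad\text{and}\qquad\|G-R\|\leq\exp\left(-(\log T)^{3/4}\right).
\end{equation}
In case \textup{(a)} we have $V=(1-1/B+o(1))\sqrt{(\log T)/L}$. In case \textup{(b)} we have
$$
V(\alpha)\geq\frac{0.31}{1-\alpha}\cdot\frac{(\log T)^{1-\alpha}}{L}.
$$
\end{lemma}

Consequently Lemma~\ref{lemsample} applies with $\eta=o(1)$, and its running time is polynomial in $\log T$. The last two lemmas describe the zeta function under the measure $\nu$. They hold in both cases (a) and (b).

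\begin{lemma}[Upper bound on the critical line]\label{lemupper}
Uniformly for $|h|\leq T/2$ we have
$$
\int|\zeta(1/2+i(t+h))|^2\,d\nu(t)\leq\exp(2V+O(L)).
$$
\end{lemma}

\begin{lemma}[Lower bound off the critical line]\label{lemlower}
Uniformly for $1/2+L^{-2}\leq\sigma<1$ we have
$$
\nu\left\{t:~\log|\zeta(\sigma+it)|<V(\sigma)-L^2\right\}=o(1).
$$
\end{lemma}

We can now prove~\eqref{main2}. The algorithm makes choice (b) and returns the number $t_0$ from Lemma~\ref{lemsample}. By Lemmas~\ref{lemsample} and~\ref{lemlower}, with probability $1-o(1)$ we have
$$
\log|\zeta(\alpha+it^*)|\geq V(\alpha)-L^2.
$$
Since $\zeta'(\sigma+it)\ll T$ for $\sigma\geq1/2$ and $t\in[T,2T]$, replacing $t^*$ by $t_0$ changes the value of $\zeta$ by $O(T^{-2})$. Now~\eqref{main2} follows from Lemma~\ref{lemweights}.\\

We turn to~\eqref{main1}, and make choice (a). Put $\delta=L^{-2}$ and $\sigma=1/2+\delta$. Let $h^*$ be a random variable, independent of $(t_0,t^*)$, with the Cauchy density
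$$
P(h)=\frac{\delta}{\pi(\delta^2+h^2)}.
$$
We will show that $|\zeta(1/2+i(t^*+h^*))|$ is large with probability $1-o(1)$. Define
$$
W(t,h)=\log|\zeta(1/2+i(t+h))|-V,
$$
and let $W_+$ and $W_-$ be the positive and negative parts of $W$. Further, let
$$
\cG=\left\{t\in[T,2T]:~\log|\zeta(\sigma+it)|\geq V(\sigma)-L^2\right\}.
$$

We first bound the mean of $W_+$. For every $A>0$ we have $W_+\leq AL+e^{2W-2AL}$. If $A$ is a sufficiently large constant, then Lemma~\ref{lemupper} gives $\int W_+(t,h)\,d\nu(t)\ll L$ for $|h|\leq T/2$. For $|h|>T/2$ we use the trivial bound $W_+\ll\log|h|$, whose integral against $P$ over this range is $O((\log T)/T)$. Therefore
\begin{equation}\label{Wplus}
\iint W_+(t,h)P(h)\,dh\,d\nu(t)\ll L.
\end{equation}

Next we bound the mean of $W$ from below. The function $f(s)=(s-1)\zeta(s)/s$ is holomorphic in $\operatorname{Re}s\geq1/2$, and $f(s)/s$ is bounded there. Hence $\log|f(s)/s|$ is at most the Poisson integral of its boundary values. The function $\log|s|$ is equal to its own Poisson integral, so the same inequality holds for $\log|f(s)|$. On the critical line we have $|f|=|\zeta|$, and we obtain
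$$
\int_{-\infty}^\infty\log|\zeta(1/2+i(t+h))|\,P(h)\,dh\geq\log|\zeta(\sigma+it)|-1,\qquad t\in[T,2T].
$$
All primes in $\cP$ are at most $\ell^B$, so $V(\sigma)\geq\ell^{-B\delta}V=V-O(V/L)$. Since also $L^2\ll V/L$, it follows that
$$
\int W(t,h)P(h)\,dh\geq-O(V/L)\qquad\text{for }t\in\cG.
$$
Together with~\eqref{Wplus} this gives
$$
\int_{\cG}\int W_-(t,h)P(h)\,dh\,d\nu(t)\ll V/L.
$$
By Markov's inequality, the pairs $(t,h)$ with $t\in\cG$ and $W(t,h)<-V/\sqrt L$ have measure $O(L^{-1/2})$ with respect to $P(h)\,dh\,d\nu(t)$. By Lemma~\ref{lemlower}, the pairs with $t\notin\cG$ have measure $o(1)$. We apply Lemma~\ref{lemsample} for each fixed $h$ and integrate over $h$. This shows that with probability $1-o(1)$
\begin{equation}\label{final}
\log|\zeta(1/2+i(t^*+h^*))|\geq(1-L^{-1/2})V=(1-1/B+o(1))\sqrt{(\log T)/L}.
\end{equation}

It remains to produce a rational output. We may write $h^*=\delta\tan(\pi U-\pi/2)$, where $U$ is uniformly distributed on $(0,1)$. With probability $1-O(\delta)$ we have $|h^*|\leq1$. In this range $dh^*/dU\ll L^2$, so from the first $10\ell$ binary digits of $U$ we can compute a rational number $h_0$ with $|h_0-h^*|\leq T^{-3}$. By~\eqref{sup} and Lemma~\ref{lemsample}, we have $t^*\in[T+2,2T-2]$ with probability $1-O(N^2/T+\eta)$.

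The algorithm returns $t=t_0+h_0$, or $t=T$ if this number is undefined or lies outside $[T,2T]$. With probability $1-o(1)$ we have $|t-t^*-h^*|\leq2T^{-3}$, and then the values of $\zeta$ at the two points differ by $O(T^{-2})$. As $1-1/B>c$, inequality~\eqref{main1} follows from~\eqref{final}. This proves Theorem~\ref{th1}.

\section{Proofs of auxiliary lemmas for Theorem~\ref{th1}}\label{seclemma}

We will use the elementary fact that distinct positive integers $u,v\leq Y$ satisfy
\begin{equation}\label{spacing}
|\log(u/v)|\geq\frac1{2Y}.
\end{equation}
We also use that the following operations can be carried out by quantum circuits, up to an error $\varepsilon$ in norm, at a cost which is polynomial in the number of qubits and in $\log(1/\varepsilon)$ (see~\cite[Chapters 3--5]{nc}):
\begin{itemize}
\item adding to one register, bitwise modulo $2$, a polynomial time computable function of another register;
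\item multiplying each basis vector by a polynomial time computable phase;
\item the Fourier transform on $\mathbb Z/K\mathbb Z$, where $K$ is a power of $2$.
\end{itemize}
Moreover, a given unit vector of dimension $d$ can be prepared at a cost polynomial in $d$ and $\log(1/\varepsilon)$.

\begin{proof}[Proof of Lemma~\ref{lemsample}]
We may assume that $\eta\leq1/10$, since otherwise any output will do. Let $K$ be a power of $2$ with $H^4\leq K<2H^4$, and put $\tau_j=T+jH/K$ for $0\leq j<K$. We use two registers. The first holds an exponent vector $(e_p)_{p\in\cP}$ with $|e_p|\leq E$; we denote the corresponding basis vector by $\ket q$, where $q=\prod p^{e_p}$. The second holds a residue modulo $K$. Put
$$
\psi_q=K^{-1/2}\sum_{0\leq j<K}q^{-i\tau_j}\ket j.
$$

\emph{Step 1: Preparation.} By~\eqref{G}, the state $\sum_qg(q)\ket q$ is a tensor product of $\#\cP$ unit vectors of dimension $2E+1$. We prepare it, put the second register into the uniform superposition, and apply the phase $\exp(-i\tau_j\sum_pe_p\log p)$. The result is $\sum_qg(q)\ket q\otimes\psi_q$. Its distance from
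$$
\Phi=\sum_{q\in\cQ_N}g(q)\ket q\otimes\psi_q
$$
is $\|G-R\|$.\\

\emph{Step 2: A decoder.} We represent residues modulo $K$ by integers $k\in(-K/2,K/2]$. Let $q\in\cQ_N$ be a number which can occur in the first register. We say that $k$ is \emph{good} for $q$ if
$$
\left|\frac{2\pi k}{H}-\log q\right|\leq\frac1{10N^2}.
$$
We claim that the exponent vector of $q$ can be computed from any good $k$ in polynomial time.

Put $\xi=2\pi k/H$. If $|\xi|>\log N+1$, then $k$ is not good for any $q$. Otherwise we compute rational approximations to $e^\xi$ and $e^{-\xi}$ with relative error at most $1/(100N^2)$. Suppose that $k$ is good for $q$. If $q\leq1$, then the first approximation differs from $q$ by less than $1/(2N^2)$, so by Legendre's theorem $q$ is one of its convergents. If $q>1$, then in the same way $1/q$ is a convergent of the second approximation. We therefore obtain a short list of elements of $\cQ_N$ which contains $q$. By~\eqref{spacing}, the logarithms of distinct elements of $\cQ_N$ differ by at least $1/(2N^2)$. Thus $q$ is the member of the list whose logarithm is closest to $\xi$, and it suffices to compute these distances with accuracy $1/(100N^2)$. Trial division by the primes of $\cP$ then gives the exponent vector.

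Let $\mathrm{dec}(k)$ be the result of this procedure, with some default value if it fails.\\

\emph{Step 3: Erasing the first register.} Let $\mathcal F\ket j=K^{-1/2}\sum_ke^{2\pi ijk/K}\ket k$. Let $q\in\cQ_N$ and $u=H(\log q)/(2\pi)$. Then $|u|\leq K/4$, so the distance from $(k-u)/K$ to the nearest integer is at least $|k-u|/(3K)$. Summing a geometric series, we see that the coefficient of $\ket k$ in $\mathcal F\psi_q$ is $O(1/|k-u|)$. If $k$ is not good for $q$, then $|k-u|>H/(20\pi N^2)\geq1$. Hence the part of $\mathcal F\psi_q$ supported on such $k$ has norm $O(NH^{-1/2})$.

Now let $\mathcal U$ be the following unitary map: apply $\mathcal F$ to the second register, add $\mathrm{dec}(k)$ bitwise modulo $2$ to the first register, and apply $\mathcal F^{-1}$ to the second register. For good $k$ the middle step replaces $\ket q$ by the zero string $\ket{\mathbf 0}$. It follows that
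$$
\big\|\,\mathcal U(\ket q\otimes\psi_q)-\ket{\mathbf 0}\otimes\psi_q\big\|\ll NH^{-1/2}.
$$
Since $\sum_{q\in\cQ_N}|g(q)|\leq N$, the vector $\mathcal U\Phi$ is within $O(N^2H^{-1/2})$ of
\begin{equation}\label{target}
\ket{\mathbf 0}\otimes\sum_{q\in\cQ_N}g(q)\psi_q=\ket{\mathbf 0}\otimes K^{-1/2}\sum_{0\leq j<K}R(\tau_j)\ket j.
\end{equation}

\emph{Step 4: Measurement.} The algorithm carries out Step 1 and applies $\mathcal U$, with a total implementation error of at most $1/H$. It then measures the second register and returns $t_0=\tau_j$. The state before the measurement is a unit vector within $O(\eta)$ of~\eqref{target}. By the Cauchy--Schwarz inequality this implies
$$
\sum_{0\leq j<K}\left|\PP(t_0=\tau_j)-K^{-1}|R(\tau_j)|^2\right|\ll\eta.
$$
Let $t^*$ be uniformly distributed on $[t_0,t_0+H/K]$. By~\eqref{sup}, on each such interval $|R(t)|^2$ varies by at most $2N^2(\log N)H^{-3}\ll\eta$. This proves the lemma.
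\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemmean}]
The product $DR$ is supported on numbers $na/b$ with $n\leq Y$ and $a,b\leq N$. By~\eqref{spacing}, the logarithms of two distinct such numbers differ by at least $1/(2YN^2)\geq1/H$. The mean value theorem of Montgomery and Vaughan~\cite{mv} states that for real frequencies $\lambda$ with mutual distances at least $1/H$ we have
$$
\int_T^{T+H}\Big|\sum_\lambda b_\lambda e^{-i\lambda t}\Big|^2dt\ll H\sum_\lambda|b_\lambda|^2.
$$
This gives the first assertion, and the second is the case $D=1$.
\end{proof}

From here to the end of this section we work with the choice~\eqref{choice} and with $H=T$.

\begin{proof}[Proof of Lemma~\ref{lemweights}]
In case (b), the product of the primes in $\cP$ is $T^{1/5+o(1)}$, while $N=\lfloor T^{9/40}\rfloor$. Hence $R=G$. The prime number theorem gives $V\ll\sqrt\ell$ and
$$
V(\alpha)=\frac{1+o(1)}{\sqrt2\,(1-\alpha)}\cdot\frac{(\ell/5)^{1-\alpha}}{L}.
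$$
The assertion follows, since $5^{\alpha-1}/\sqrt2>1/\sqrt{10}>0.31$.

In case (a) we have $r_p^2\leq1/(4\log\ell)$, and by the prime number theorem
$$
\sum_{p\in\cP}\frac1{p\log p}=\frac{1-1/B+o(1)}{\log\ell}.
$$
This gives the formula for $V$, and also
$$
\sum_{p\in\cP}r_p^2\log p=\left(\frac14-\frac1{4B}+o(1)\right)\log T.
$$
The numbers $g(q)^2$ form a probability distribution on the fractions $q=a/b$, written in lowest terms. Under this distribution the exponents $e_p\in\{-1,0,1\}$ are independent and symmetric, and $e_p=1$ has probability at most $r_p^2$. The quantity $\|G-R\|^2$ is the probability that $a>N$ or $b>N$. Let $\kappa=L^{-2}$, so that $p^\kappa-1=(1+o(1))\kappa\log p$ uniformly for $p\in\cP$. Markov's inequality for $a^\kappa$ and $b^\kappa$ gives
$$
\|G-R\|^2\leq2N^{-\kappa}\prod_{p\in\cP}\left(1+r_p^2(p^\kappa-1)\right)\leq2\exp\left(-\left(\frac1{8B}+o(1)\right)\frac{\log T}{L^2}\right).
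$$
This implies~\eqref{standing}.
\end{proof}

For the two remaining lemmas we need some preparation. We write $F_1\preceq F_2$ if the coefficients satisfy $|f_1(q)|\leq f_2(q)$ for all $q$. This relation is preserved under products, and it implies $\|F_1\|\leq\|F_2\|$. Since the coefficients of $G$ are non-negative, we have $R\preceq G$ and $G-R\preceq G$. We put
$$
Z_{\sigma,x}=\prod_{p\leq x}\left(1-X_pp^{-\sigma}\right)^{-1},\qquad Z=Z_{1/2,T}.
$$

\begin{lemma}\label{lemeuler}
Let $k\in\{-1,1,2\}$, $\sigma\geq1/2$ and $\max\cP\leq x\leq T$. Then
$$
\|Z_{\sigma,x}^kG\|=\exp(kV(\sigma)+O(L)).
$$
\end{lemma}

\begin{proof}
Put $r_p=0$ for $p\notin\cP$. By independence, $\|Z_{\sigma,x}^kG\|^2$ is the product over $p\leq x$ of
$$
\frac1{2\pi}\int_0^{2\pi}\left|1-\frac{e^{i\theta}}{p^\sigma}\right|^{-2k}\frac{(1+2r_p\cos\theta)^2}{1+2r_p^2}\,d\theta=1+\frac{2k}{p^\sigma}\cdot\frac{2r_p}{1+2r_p^2}+O\left(\frac1p\right).
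$$
Each of these integrals lies between two positive absolute constants. We may therefore take logarithms with an error $O(1/p)$, and the lemma follows from $\sum_{p\leq T}1/p\ll L$.
\end{proof}

We write $\|\cdot\|_\nu$ for the norm in $L^2(\nu)$. Let $d_1(n)=1$, and let $d_2(n)$ be the number of divisors of $n$.

\begin{lemma}\label{lemmax}
Let $k\in\{1,2\}$, and let $|a_n|\leq d_k(n)n^{-1/2}$ for all $n\leq\sqrt T$. Then
$$
\bigg\|\max_{y\leq\sqrt T}\Big|\sum_{n\leq y}a_nn^{-it}\Big|\bigg\|_\nu\leq\exp(kV+O(L)).
$$
\end{lemma}

\begin{proof}
For an interval $I$ let $D_I=\sum_{n\in I,\,n\leq\sqrt T}a_nX(n)$, and let $D_I^+$ be the same sum with $|a_n|$ in place of $a_n$. Let $\mathcal I_j$ be the family of intervals $(u2^j,(u+1)2^j]$ with integers $u\geq0$. Every initial segment of the integers in $[1,\sqrt T]$ is a disjoint union of such intervals, with at most one from each family, and with $2^j\leq\sqrt T$. So the square of the maximum is
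$$
\ll(\log T)\sum_{1\leq2^j\leq\sqrt T}\ \sum_{I\in\mathcal I_j}|D_I(t)|^2.
$$
We have $2\sqrt T N^2\leq T$, so Lemma~\ref{lemmean} applies. The series $D_I^+G$ have non-negative coefficients, and hence non-negative inner products with one another. For each $j$ we obtain
$$
\sum_{I\in\mathcal I_j}\|D_I\|_\nu^2\ll\sum_{I\in\mathcal I_j}\|D_I^+G\|^2\leq\Big\|\sum_{I\in\mathcal I_j}D_I^+G\Big\|^2\leq\|Z^kG\|^2.
$$
Now we use Lemma~\ref{lemeuler}, and absorb the powers of $\log T$ into $\exp(O(L))$.
\end{proof}

We will apply the approximate functional equation~\cite[Chapter IV]{titch} in the following form. For $s=\sigma+i\tau$ with $1/2\leq\sigma<1$ and $T/2\leq\tau\leq5T/2$, and for $y=\sqrt{\tau/(2\pi)}\leq\sqrt T$, we have
\begin{equation}\label{afe}
\zeta(s)=\sum_{n\leq y}n^{-s}+\chi(s)\sum_{n\leq y}n^{s-1}+O(T^{-1/5}),\qquad\text{where }\chi(s)\ll T^{1/2-\sigma}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lemupper}]
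For $\sigma=1/2$ the two sums in~\eqref{afe} have the same absolute value. We apply Lemma~\ref{lemmax} with $k=1$ and $a_n=n^{-1/2-ih}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemlower}]
Write $\sigma=1/2+\delta$ and $x=T^{1/4}$, and put
$$
S=\sum_{n\leq x}\frac{X(n)}{n^\sigma},\qquad M=\sum_{n\leq x}\frac{\mu(n)X(n)}{n^\sigma}.
$$
We call a quantity \emph{negligible} if it is $O(\exp(-(\log T)^{0.7}))$. We have $x^{-\delta}\leq\exp(-(\log T)/(4L^2))$. By~\eqref{standing}, both $x^{-\delta}$ and $\|G-R\|^{1/2}$ remain negligible after multiplication by $\exp(O(V+L))$.

First we compare $\zeta$ with $S$. By~\eqref{afe}, with $y=\sqrt{t/(2\pi)}$,
$$
|\zeta(\sigma+it)-S(t)|\ll\Big|\sum_{x<n\leq y}n^{-\sigma-it}\Big|+T^{-\delta}\Big|\sum_{n\leq y}n^{\delta-1/2-it}\Big|+T^{-1/5}.
$$
The coefficients of the first sum are at most $x^{-\delta}n^{-1/2}$, and those of the second are at most $T^{\delta/2}n^{-1/2}$. So Lemma~\ref{lemmax} shows that $\|\zeta(\sigma+it)-S(t)\|_\nu$ is negligible.

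Next, $SM-1$ is supported on the integers $n\in(x,\sqrt T]$, and its coefficients are at most $x^{-\delta}d_2(n)n^{-1/2}$ in absolute value. By Lemma~\ref{lemmax} with $k=2$, the norm $\|SM-1\|_\nu$ is negligible as well.

Finally we show that $M$ is small. By Lemma~\ref{lemmean},
\begin{equation}\label{three}
\|M\|_\nu\ll\|MR\|\leq\|Z_{\sigma,x}^{-1}G\|+\|(M-Z_{\sigma,x}^{-1})R\|+\|Z_{\sigma,x}^{-1}(G-R)\|.
\end{equation}
The first term on the right is $\exp(-V(\sigma)+O(L))$ by Lemma~\ref{lemeuler}. The series $M-Z_{\sigma,x}^{-1}$ is supported on integers $n>x$, and so $M-Z_{\sigma,x}^{-1}\preceq x^{-\delta}Z$. Hence the second term is at most $x^{-\delta}\|ZG\|$, which is negligible. The third term is at most $\|Z(G-R)\|$. The coefficients of $Z(G-R)$ are non-negative and do not exceed those of $ZG$. Therefore
$$
\|Z(G-R)\|^2\leq\E\left[Z(G-R)\overline{ZG}\right]=\E\left[(G-R)|Z|^2\,\overline G\right]\leq\|G-R\|\cdot\|Z^2G\|,
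$$
and the third term is negligible by Lemma~\ref{lemeuler}. Since $0\leq V(\sigma)\leq(\log T)^{2/3}$, we conclude from~\eqref{three} that $\|M\|_\nu\leq\exp(-V(\sigma)+O(L))$.

We apply Markov's inequality to these three estimates. Outside a set of $\nu$-measure $o(1)$ we have
$$
|\zeta(\sigma+it)-S(t)|\leq\tfrac12e^{-L^2},\qquad|S(t)M(t)-1|\leq\tfrac14,\qquad|M(t)|\leq\tfrac12e^{L^2-V(\sigma)}.
$$
For such $t$ we get $|\zeta(\sigma+it)M(t)|\geq1/2$, and hence $|\zeta(\sigma+it)|\geq e^{V(\sigma)-L^2}$.
\end{proof}

\section{Proof of Theorem~\ref{th2}}\label{secth2}

Only Lemmas~\ref{lemsample} and~\ref{lemmean} are needed here, and all implied constants in this section are absolute. Let $m_0$ be a sufficiently large absolute constant. Let $m$ be the least integer with $2^m\geq2^{m_0}n$, and put
$$
E=64k^2m,\qquad N=(p_1\cdots p_n)^E,\qquad H=N^6.
$$
Then $\log H\ll k^2n(\log n)^2$. With $\omega_j=e^{2\pi i\theta_j}$ we choose
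$$
G=\prod_{j=1}^n\binom{2E}{E}^{-1/2}\left(1+\overline{\omega_j}X_{p_j}\right)^E.
$$
This is of the form~\eqref{G}, and $R=G$. So Lemma~\ref{lemsample} applies with $\eta=1/N$, and it runs within the required time.\\

Let $D_j=(1-\overline{\omega_j}X_{p_j})^m$. It is supported on integers not exceeding $N$, and $2N^3\leq H$. By Lemma~\ref{lemmean} and the beta integral,
\begin{align*}
\int\left|p_j^{-it}-\omega_j\right|^{2m}d\nu(t)\ll\|D_jG\|^2&=4^m\,\frac{\int_0^{\pi/2}(\sin\phi)^{2m}(\cos\phi)^{2E}\,d\phi}{\int_0^{\pi/2}(\cos\phi)^{2E}\,d\phi}\\
&=4^m\prod_{v=0}^{m-1}\frac{v+1/2}{E+1+v}\leq\left(\frac{4m}E\right)^m.
\end{align*}
By Markov's inequality, the set of $t$ with $|p_j^{-it}-\omega_j|>1/(2k)$ has $\nu$-measure $\ll(16k^2m/E)^m=4^{-m}$. Summing over $j$, we obtain
$$
\PP\left(\max_{j\leq n}\left|p_j^{-it^*}-\omega_j\right|>\frac1{2k}\right)\ll n4^{-m}+\frac1N.
$$
If $m_0$ is large enough, then this probability is at most $1/2$. Passing from $t^*$ to the output $t_0$ changes each $p_j^{-it}$ by at most $H^{-3}\log p_n\leq1/(8k)$.\\

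The algorithm now computes $\max_j|p_j^{-it_0}-\omega_j|$ with an error of at most $1/(8k)$. It returns $t_0$ if the computed value is at most $3/(4k)$, and otherwise starts again. Every returned value satisfies the required inequalities, and each round succeeds with probability at least $1/2$. This proves Theorem~\ref{th2}.\\

We also justify the remark after the theorem. Suppose that every target has a solution in an interval of length $H$. Take a grid of spacing $1/(2\log p_n)$ in this interval. Then every point of the $n$-dimensional torus is within distance $1$, in each coordinate, of the vector $(p_j^{-it})_{j\leq n}$ for some grid point $t$. Each grid point accounts for a set of measure $3^{-n}$. Hence $2H\log p_n+1\geq3^n$, which forces $H>e^n$ for large $n$.

\section{Concluding remarks}\label{secconc}

The resonators of~\cite{aist} and~\cite{bs} involve integers far larger than $T$. This is the source of the additional factors $(\log\log T)^{1-\alpha}$ and $\sqrt{\log\log\log T}$ which are missing from Theorem~\ref{th1}. In those papers it does no harm if many frequencies are very close together, because all coefficients are positive. In Step~3 of the proof of Lemma~\ref{lemsample} positivity is of no use, since the frequency has to be identified before it can be erased.\\

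To reach Montgomery's order by our method, one would have to recover a typical divisor of $p_1\cdots p_n$ efficiently from $O(n)$ binary digits of its logarithm. Continued fractions need a number of digits of order $n\log n$. Such a decoder would show in particular that most of these divisors are well separated. This is closely related to the question, raised in a footnote of~\cite{aist}, about the mean square of a finite Euler product over an interval of exponential length.\\

For the same reason, one should not expect the method to apply to arbitrary frequencies, such as the ordinates of the zeros of $\zeta$. The decoder depends on the fact that the exponential of an integer linear combination of the numbers $\log p$ is a rational number which is easy to factor.\\

Finally, it would be interesting to know whether a classical polynomial time algorithm can find $t\in[T,2T]$ with $\log|\zeta(1/2+it)|\geq(\log T)^{\theta}$ for some $\theta>1/4$. Theorem~\ref{th2} may be the better test case for such questions, because its solutions can be checked on a classical computer.

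\end{document}
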